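\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Bodies sliding through an ideal gas]{Brownian motion and single-file
diffusion of bodies sliding through an ideal gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rayleigh gas, recollisions, invariance principle, single-file diffusion}
\subjclass[2020]{82C05, 60F17, 60K35, 70F45}

\begin{abstract}
A rigid body slides along a line or a plane inside an infinite ideal gas of
higher dimension. The gas is in thermal equilibrium and all collisions are
elastic. We prove that the position of the body converges under diffusive
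scaling to a nondegenerate Brownian motion. The mass of the body and the
density of the gas are arbitrary and fixed. In the plane the body may rotate
and need not be convex. For infinitely many discs sliding on one line, we
prove that the mean square displacement of a tagged disc has exact order
$t^{1/2}$.
\end{abstract}

\maketitle

\section{Introduction}

Most derivations of Brownian motion from mechanics send a parameter to a
limit. The body becomes infinitely heavy, or the gas infinitely dilute, and a
gas particle then almost never hits the body twice. Here all parameters stay
fixed and only the time grows. Does the body still diffuse? We show that it
does if it slides along a line or a plane while the gas fills a space of
higher dimension.

The difficulty is memory. A particle that has hit the body may hit it again,
any number of times and after any delay. A light body can be caged by its
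neighbors, and a nonconvex body can hold particles in its cavities. We have no
small parameter that makes these events rare. The dynamics is deterministic,
so all the randomness must come from the initial state.

The limit of a heavy body was treated by Holley \cite{Ho} on the line and by
D\"urr, Goldstein and Lebowitz \cite{DGL1,DGL2} for a ball and for a rotating
convex body. Other limits in which recollisions disappear are studied in
\cite{BGS,BL}. The effect of recollisions on a disc that moves along its axis
through a continuum of particles is the subject of \cite{CMP}. The problem at
fixed parameters is surveyed in \cite{ST2}. On the line it was solved for equal
masses by Harris \cite{Ha} and Spitzer \cite{Sp}, and two-sided diffusive
bounds for other masses were proved in \cite{SS,ST1}. Closest to our setting
are models in which each gas particle interacts for a limited time. These
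include a molecule between semipermeable barriers \cite{ET}, a stick in a
planar gas with a special velocity distribution \cite{CD}, and a driven
particle in a one-dimensional medium with lifetimes \cite{PSV}. We know of no
published invariance principle at fixed parameters for a body in a Maxwellian
gas in dimension $d\ge2$.

Our setting is the following. The gas fills $\R^k\times\R^{d-k}$, where
$k\in\{1,2\}$ and $d>k$. The body is a product $B\times\Lambda$ that moves
parallel to $\R^k$. The two physical cases to keep in mind are a rod moving
along its normal in a planar gas, and a puck of arbitrary shape that slides and
spins in a three-dimensional gas. Only the particles inside the layer
$\R^k\times\Lambda$ can affect the motion. Collisions do not change their
transverse velocities, so each one stays in the layer for a time fixed in
advance, which we call its lifetime. In a Maxwellian gas the lifetimes have a
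heavy tail. If $d-k=1$, the particles that will stay for more than time $T$
have density of order $1/T$.

Informally, our main result says that the position of the body converges to a
Brownian motion with a positive diffusion constant, for every mass, density and
smooth shape. Our second result concerns infinitely many discs on one line.
Without the gas a tagged disc moves a distance of order $t^{1/2}$ \cite{Sp}.
With a gas of any positive density, we prove that it moves a distance of order
$t^{1/4}$. This is the single-file law, known for Brownian particles \cite{Ha}
and for the exclusion process \cite{Ar}. Here it follows from Newton's
equations. Both results are stated in Section \ref{sec:setup}. We do not treat
a body that is free to move in all $d$ directions. For the file of discs we
determine the exponent but not a limit law.

The proofs rest on one observation. The future does not depend on how long a
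particle has already been in the layer. An old particle is therefore
interchangeable with one that has just entered, whatever its past collisions.
In Section \ref{sec:entries} we use this to write the displacement of the body
in terms of a forward and a backward martingale. This gives diffusive upper
bounds in every $L^p$. Decompositions of this type go back to Lyons and Zheng
\cite{LZ}, and our test function is a smooth version of the counting of
particles on one side of the body in \cite{SS,ST1}.

Section \ref{sec:recollisions} is the most delicate part. There we estimate how
much a single particle can change the expected displacement. Adding up its
effect over successive unit time intervals just fails when $d-k=1$. We
therefore stop the sum after the particle has visited the body $\sqrt T$ times.
Few particles reach this count, because each of them uses up many visits, and
their remaining effect is controlled by the $L^p$ bounds. In Section
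\ref{sec:proof1} we conclude by the resolvent method of \cite{KV,MW}. Section
\ref{sec:proof2} treats the file of discs.

\section{Assumptions and preliminaries}\label{sec:setup}

Positions are written $(x,y)\in\R^k\times\R^{d-k}$ and velocities $(v,w)$. The
gas consists of points of mass $1$ that do not interact with one another.
Initially they form a Poisson process of density $\rho>0$ outside the bodies,
with independent standard Gaussian velocities. We fix a closed ball
$\Lambda\subset\R^{d-k}$ and a mass $M>0$, and consider two systems.

\emph{System I} has one body, which occupies
$(Q(t)+B_{\theta(t)})\times\Lambda$. If $k=1$, then $B$ is an interval of
positive length. If $k=2$, then $B$ is a compact region bounded by a smooth
simple closed curve, and $B_\theta$ is its rotation through the angle $\theta$
about the center of mass, which we place at $0$. The moment of inertia is
$I>0$. We put $V=\dot Q$ and $\Omega=\dot\theta$. If $B$ is a disc, we assume
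that its center is the center of mass. In that case, and when $k=1$, we omit
$\theta$ and $\Omega$. Initially $Q=0$, the angle is uniform, and $(V,\Omega)$
is independent of it with density proportional to
$e^{-(M|V|^2+I\Omega^2)/2}$.

Suppose a particle hits the side of the body at $Q+x$, where $\hat n$ is the
outward normal to $B_\theta$ at $x$. Then $w$ is unchanged and
\begin{equation}\label{collision}
v'=v+J\hat n,\qquad V'=V-\frac JM\hat n,\qquad
\Omega'=\Omega-\frac JI\,x^\perp\!\cdot\hat n,\qquad
J=\frac{2(V+\Omega x^\perp-v)\cdot\hat n}
{1+M^{-1}+I^{-1}(x^\perp\!\cdot\hat n)^2}.
\end{equation}
A particle that hits $(Q+B_\theta)\times\partial\Lambda$ is reflected
specularly and does not affect the body.

\emph{System II} has $k=1$ and infinitely many discs
$\{q_i(t)\}\times\Lambda$, $i\in\mathbb Z$, each of mass $M$. They collide
elastically with the gas and with one another, and so keep their order.
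Initially the $q_i$ form a Poisson process of density $\alpha>0$, labeled so
that $q_{-1}<0<q_0$. The velocities $V_i$ are independent centered Gaussians of
variance $1/M$.

We write $\PP$ and $\E$ for probability and expectation, and $\|\cdot\|_p$ for
the norm of $L^p(\PP)$. Constants may depend on $p$ and on the parameters of
the system.

\begin{theorem}\label{th:one}
In System I there are constants $D\in(0,\infty)$ and $\delta>0$ with the
following properties. As $\varepsilon\to0$, the process
$\varepsilon Q(t/\varepsilon^2)$ converges in law in $C([0,\infty);\R^k)$ to
$\sqrt{2D}$ times a standard Brownian motion. Moreover,
\[
\big|\,\E|Q(t)|^2-2kDt\,\big|\le Ct^{1-\delta}\qquad\text{for }t\ge1.
\]
\end{theorem}

\begin{theorem}\label{th:two}
In System II, for every $p\in[1,\infty)$ there are positive constants $c,C,t_0$
such that
\[
c\,t^{1/4}\le\|q_0(t)-q_0(0)\|_p\le C\,t^{1/4}\qquad\text{for }t\ge t_0.
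\]
\end{theorem}

\begin{example}
Let $d=2$ and $k=1$. The body is a rectangle moving along one of its axes. The
law of $Q$ does not depend on the length of $B$, so Theorem \ref{th:one} also
covers a rod of zero thickness.
\end{example}

\begin{example}
Let $d=3$ and $k=2$. The body is a prism that slides and spins. Its cross
section may be a ratchet or may have deep cavities, and it may be much lighter
than a gas particle.
\end{example}

\begin{example}
Let $d=3$ in System II. The discs are threaded on a straight wire. The gas
between two neighbors transmits pressure and leaks in and out at the rim.
\end{example}

We now reduce the problem to the layer $\R^k\times\Lambda$. Since $\Lambda$ is
convex, a particle that leaves the layer, or is reflected at its boundary,
never returns. The particles that arrive at the layer form a Poisson process,
which is independent of the initial state inside the layer. Its intensity is
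\[
dt\,dz\,b(\ell)\,d\ell,\qquad z=(x,v),\qquad
dz=(2\pi)^{-k/2}e^{-|v|^2/2}\,dx\,dv,
\]
where $\ell$ is the lifetime. We call an arrival an \emph{entry} unless the
body blocks it. If $\Lambda=[-1,1]$, then
$b(\ell)=8\rho(2\pi)^{-1/2}\ell^{-3}e^{-2/\ell^2}$. In general $b$ is an
average of similar expressions over the chords of $\Lambda$. A lifetime longer
than $\ell$ requires $|w|\le C/\ell$, and such particles have flux
$O(\ell^{-2})$. Thus
\begin{equation}\label{bn}
b\text{ is continuous and positive on }(0,\infty),\qquad
n(\ell):=\int_\ell^\infty b\le\frac C{(1+\ell)^2}.
\end{equation}
These are the only properties of $b$ that we use.

From now on, in System I the position $x$ is measured from $Q(t)$ and $dz$ is
restricted to $x\notin B_\theta$. The \emph{state} is $\omega=(\xi,\eta)$. Here
$\xi$ describes the bodies, so $\xi=(\theta,V,\Omega)$ in System I. The set
$\eta$ consists of the particles $z_\ell=(z,\ell)$ in the layer, each marked
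with its \emph{remaining} lifetime. The state does not record their ages. Under
the initial law $P$, and given $\xi$, the set $\eta$ is Poisson with intensity
$d\nu=n(\ell)\,dz\,d\ell$.

Let $\bP=P(d\omega)\,dz$, which is a $\sigma$-finite measure. Let $\bE$ denote
integration with respect to $\bP$ and the future arrivals, and let
$\|\cdot\|_*$ be the corresponding $L^2$ norm. We put
$D_\ell f(\omega,z)=f(\omega+z_\ell)-f(\omega)$. We shall use the Mecke formula
and the Poincar\'e inequality \cite[Theorems 4.1 and 18.7]{LP}:
\begin{gather}
\E\sum_{z_\ell\in\eta}f(\omega,z_\ell)
=\int_0^\infty n(\ell)\,\bE f(\omega+z_\ell,z_\ell)\,d\ell,\label{mecke}\\
\|f-\E(f\,|\,\xi)\|_2^2\le\int_0^\infty n(\ell)\,\|D_\ell f\|_*^2\,d\ell.
\label{poincare}
\end{gather}
The Mecke formula also applies to the arrivals, with $b$ in place of $n$.

\begin{lemma}\label{lem:dyn}
\textup{(i)} In both systems the motion is almost surely defined for all times,
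with locally finitely many collisions, and $\omega(t)$ is a stationary Markov
process.

\textup{(ii)} Add one particle $z$ that never leaves the layer. Let $z(t)$ be
its state and $\omega^z(t)$ the state of everything else. Then the Markov
process $(\omega^z(t),z(t))$ preserves $\bP$.
\end{lemma}

\begin{proof}
First replace $\R^k$ by a torus of side $N$. Between entries and exits, the
motion is a billiard in a compact region with piecewise smooth boundary. For
almost all data such a billiard is defined for all times and has locally
finitely many reflections, and it preserves the Liouville measure
\cite[Chapter 6]{CFS}. The probability that an arrival is blocked does not
depend on the state. Condition on the entry and exit times of all particles.
The Gibbs law of the positions and velocities is preserved by the billiard
flow, by the insertion of an independent particle, and by the deletion of a
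particle. Hence it holds at every time. It follows that $P$ is invariant. This
remains true if each particle is also marked with its age $a$, the pair
$(a,\ell)$ having intensity $b(a+\ell)\,da\,d\ell$.

By stationarity, the expected number of collisions and entries up to time $t$
that produce a speed above $s$ is at most $CN^kte^{-cs^2}$. So no speed exceeds
$\log N$ up to time $t$, except with a probability that is summable along
$N=2^j$. All interactions are by contact. Therefore the motions on the tori of
sides $N$ and $2N$, built from the same data, almost surely agree up to time
$t$ in the region $|x|\le N/4$ for all large $N=2^j$. Their limit is the motion
in (i).

The particles with $\ell>t$ at time $0$ are exactly those with $a>t$ at time
$t$. Sum a function $f(\omega(t)-z_\ell,z)$ over these particles, and apply the
Mecke formula once at time $0$ and once at time $t$. After dividing by
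$\int_t^\infty n$ we obtain $\bE f(\omega^z(t),z(t))=\bE f(\omega,z)$, which is
(ii).
\end{proof}

We write $P_t$ and $\mathcal P_t$ for the semigroups of the processes in (i)
and (ii). They are contractions of $L^2(P)$ and $L^2(\bP)$ respectively.

\section{Effect of the entries and exits on the bodies}\label{sec:entries}

Let $G=G(\xi,z_\ell)$ vanish unless $1\le\ell\le2$. For $p\ge2$ we define
\begin{gather*}
\widehat G(\omega)=\sum_{z_\ell\in\eta}G-\int G\,d\nu,\qquad
\mathcal M_G(t)=\sum_{\text{entries in }(0,t]}G
-\int_0^t\!\!\int G\,b\,dz\,d\ell\,ds,\\
[G]_p=\Big\|\Big(\int G^2d\nu\Big)^{1/2}\Big\|_p
+\Big\|\Big(\int|G|^pd\nu\Big)^{1/p}\Big\|_p.
\end{gather*}
The next lemma is where we use that the state forgets the ages.

\begin{lemma}\label{lem:fb}
For $p\ge2$ and $t\ge1$ we have $\|\widehat G\|_p\le C[G]_p$ and
\[
\|\mathcal M_G(t)\|_p+\Big\|\int_0^t\widehat G(\omega(s))\,ds\Big\|_p
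\le C\sqrt t\,[G]_p.
\]
\end{lemma}

\begin{proof}
We recall the Burkholder--Rosenthal inequality \cite{Bu}. If a point process
has a compensator $\kappa$ that is continuous in time, then the compensated sum
of a predictable function $\Gamma$ has $p$th moment at most
\[
C\,\E\Big(\int\Gamma^2d\kappa\Big)^{p/2}+C\,\E\int|\Gamma|^pd\kappa.
\]
On $[1,2]$ the ratio $b/n$ is bounded above and below. So this inequality,
together with Jensen's inequality and stationarity, gives the bound on
$\mathcal M_G$. The usual moment bounds for Poisson sums, applied given $\xi$,
show that $\widehat G$ and $(\sum_\eta G^2)^{1/2}$ have $L^p$ norms at most
$C[G]_p$.

Now let $\Phi(s,z_\ell)\ge0$ depend on the trajectory of $\omega$ from time $s$
on. We claim that
\begin{equation}\label{backward}
\E\sum_{\text{entries }(s,z_\ell)}\Phi(s,z_\ell)
=\E\int\sum_{z_\ell\in\eta(s)}\frac{b(\ell)}{n(\ell)}\,\Phi(s,z_\ell)\,ds.
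\end{equation}
By the Markov property we may replace $\Phi$ by a function $\bar\Phi$ of $s$,
$z_\ell$ and the state just after time $s$. Both sides are then equal to
$\iint b(\ell)\,\bE\bar\Phi(s,z_\ell,\omega+z_\ell)\,d\ell\,ds$. For the left
side we use the Mecke formula for the arrivals, and for the right side we use
\eqref{mecke}.

Identity \eqref{backward} gives the compensator of the entries in reversed
time. Taking $\Gamma=Gn/b$, we see that
\[
\widetilde{\mathcal M}(r)=\sum_{\text{entries in }(r,t]}\Gamma
-\int_r^t\sum_{z_\ell\in\eta(s)}G\,ds
\]
is a martingale as $r$ decreases from $t$ to $0$, for the $\sigma$-fields
generated by $(\omega(s))_{s\ge r}$. The Burkholder--Rosenthal inequality gives
$\|\widetilde{\mathcal M}(0)\|_p\le C\sqrt t\,[G]_p$. Finally,
\[
\int_0^t\widehat G(\omega(s))\,ds
=\mathcal M_\Gamma(t)-\widetilde{\mathcal M}(0).\qedhere
\]
\end{proof}

We fix a smooth function $\psi(\ell)$ supported in $(1,2)$ with $\int\psi n=1$.
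Note that $\int\psi'n=\int\psi b$.

\begin{lemma}\label{lem:upper}
In System I we have $\|Q(t)\|_p\le C\sqrt t$ for all $t\ge0$ and $p<\infty$.
\end{lemma}

\begin{proof}
For $t\le1$ this follows from stationarity. Let $e$ be a unit vector. Choose
$h\in C_c^\infty(\R^k)$ with $h(x)=x\cdot e$ on a ball about $0$ that contains
$B$. Put $H=\psi(\ell)h(x)$ and $f=\sum_\eta H$. Then $f$ does not jump at
collisions or exits. Between entries its derivative is $\sum_\eta G$, where
\[
G=\psi(\ell)\nabla h(x)\cdot(v-V)-\psi'(\ell)h(x).
\]
Since $\int_{B_\theta^c}\nabla h=-\int_{B_\theta}\nabla h=-|B|e$, we have
\[
\int G\,d\nu=|B|\,V\cdot e-\int H\,b\,dz\,d\ell.
\]
The last term cancels the compensator of the jumps of $f$ at entries. Hence
\[
|B|\,Q(t)\cdot e=f(\omega(t))-f(\omega(0))-\mathcal M_H(t)
-\int_0^t\widehat G(\omega(s))\,ds.
\]
The quantities $\|f\|_p$, $[H]_p$ and $[G]_p$ are finite, so Lemma
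\ref{lem:fb} applies.
\end{proof}

For System II we fix a smooth function $\varphi_0\ge0$ supported in $(-1,1)$
with integral $1$. For $L\ge1$ we put
\begin{equation}\label{Jdef}
\varphi(x)=\frac1L\varphi_0\Big(\frac xL\Big),\qquad
j(\omega)=\sum_i\varphi(q_i)V_i,\qquad
\mathcal J(t)=\int_0^tj(\omega(s))\,ds.
\end{equation}

\begin{lemma}\label{lem:upper2}
In System II we have $\|\mathcal J(t)\|_p\le C\sqrt{t/L}$ for all $t\ge0$,
$L\ge1$ and $p<\infty$.
\end{lemma}

\begin{proof}
For $t\le1$ we use $\|j\|_p\le CL^{-1/2}$. Let $h$ be odd, supported in
$[-1,1]$ and smooth on $[0,\infty)$, with $h(0+)=1/2$. Put
$H=\psi(\ell)\sum_i\varphi(q_i)h(x-q_i)$ and $f=\sum_\eta H$. No particle in
the layer crosses a disc, so again $f$ does not jump at collisions or exits.
Between entries its derivative is $\sum_\eta G$, where
\[
G=\sum_i\Big\{\psi\,\varphi(q_i)h'(x-q_i)(v-V_i)
+\big(\psi\,\varphi'(q_i)V_i-\psi'\varphi(q_i)\big)h(x-q_i)\Big\}.
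\]
Now $\int h=0$ and $\int_{x\ne0}h'=-1$. Hence $\int H\,dz=0$ and
$\int G\,d\nu=j$, so that
\[
\mathcal J(t)=\widehat H(\omega(t))-\widehat H(\omega(0))-\mathcal M_H(t)
-\int_0^t\widehat G(\omega(s))\,ds.
\]
Both $G$ and $H$ vanish for $|x|>L+1$. Both are bounded by
$CL^{-1}(1+|v|)\sum_{|x-q_i|\le1}(1+|V_i|)$. By Minkowski's inequality,
$[G]_p+[H]_p\le CL^{-1/2}$. We apply Lemma \ref{lem:fb}.
\end{proof}

The lower bounds will come from the balance of momentum. Let $e$ be a unit
vector and $\chi\in C_c^\infty(\R^k)$. In System I we assume that $\chi=1$ on a
ball about $0$ that contains $B$. We define
\[
\Psi=MV\cdot e+\sum_\eta\chi(x)\,v\cdot e\quad\text{in System I},\qquad
\Psi=\sum_i\chi(q_i)MV_i+\sum_\eta\chi(x)\,v\quad\text{in System II},
\]
with $e=1$ in the second case. Collisions conserve $\Psi$. Let $\Psi'$ be its
derivative under free motion, and let $\mathcal N(t)$ be the sum of
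$\chi(x)v\cdot e$ over the entries in $(0,t]$. Note that $\mathcal N$ is a
martingale.

\begin{lemma}\label{lem:mom}
For every $U\in L^2(P)$ and $t\ge0$,
\[
\E[U\Psi]=\E\Big[U(\omega(t))\Big(\Psi(\omega(0))
+\int_0^t\Psi'(\omega(s))\,ds+\mathcal N(t)\Big)\Big].
\]
\end{lemma}

\begin{proof}
The expression in the large parentheses is $\Psi(\omega(t))$ plus the sum of
$\chi(x)v\cdot e$ over the exits in $(0,t]$. Each particle exits at a time
determined by its own data. By the Mecke formula and Lemma
\ref{lem:dyn}(ii), the pair formed by the remaining state and the exiting
particle at time $s$ has intensity $(n(s)+\int_0^sb)\,\bP\,ds=n(0)\,\bP\,ds$.
So the exits contribute
\[
n(0)\int_0^t\bE\big[P_{t-s}U(\omega)\,\chi(x)\,v\cdot e\big]\,ds.
\]
This vanishes because $v$ has mean zero.
\end{proof}

\section{Effect of the recollisions on the body}\label{sec:recollisions}

This section concerns System I. We fix a unit vector $e$, let $T\ge2$ and
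$\lambda=1/T$, and define
\[
F=\int_0^\infty e^{-\lambda t}\,V(t)\cdot e\,dt,\qquad
u(\omega)=u_\lambda(\omega)=\E(F\,|\,\omega(0)=\omega),\qquad
g_\ell=D_\ell u.
\]
Thus $g_\ell$ is the effect on the expected displacement of one particle with
lifetime $\ell$, all its recollisions included. We ignore null sets of
lifetimes. Since $F=\lambda\int_0^\infty e^{-\lambda t}Q(t)\cdot e\,dt$, Lemma
\ref{lem:upper} gives
\begin{equation}\label{Lp}
\|u\|_p\le\|F\|_p\le C\sqrt T\qquad\text{for every }p<\infty.
\end{equation}
Our goal is to improve this by a power of $T$ for $\|u\|_2$.

If the arrivals are the same, the systems started from $\omega+z_{t+r}$ and
$\omega+z_t$ move identically up to time $t$. At that time their states are
$\omega^z(t)+z(t)_r$ and $\omega^z(t)$. Therefore
\begin{equation}\label{cocycle}
g_{t+r}=g_t+e^{-\lambda t}\,\mathcal P_tg_r.
\end{equation}

\begin{lemma}\label{lem:energy}
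Let $\mathcal E=\int_0^\infty b(\ell)\|g_\ell\|_*^2\,d\ell$. Then
\[
\mathcal E\le2\lambda\|F\|_2^2\le C,\qquad
\|g_\ell\|_*\le C(1+\ell\wedge T)\sqrt{\mathcal E}.
\]
\end{lemma}

\begin{proof}
Let $S$ be a set of triples $(\omega,z,\ell)$ of finite measure on which $g$ is
bounded, and let $\mathcal E_S$ be the part of $\mathcal E$ that comes from
$S$. Let $Z$ be the compensated sum of
$e^{-\lambda t}(\one_Sg_\ell)(\omega(t-),z)$ over all entries $(t,z_\ell)$.
Then $\E Z^2=\mathcal E_S/2\lambda$. An additional entry $(t,z_\ell)$ changes
the conditional expectation of $F$ by $e^{-\lambda t}g_\ell(\omega(t-),z)$. So
the Mecke formula gives $\E FZ=\mathcal E_S/2\lambda$ as well. By the
Cauchy--Schwarz inequality, $\mathcal E_S\le2\lambda\|F\|_2^2$. We let $S$
increase to the whole space and use \eqref{Lp}.

By \eqref{cocycle} we have $\|g_t\|_*\le\|g_{t+r}\|_*+\|g_r\|_*$. We average
over $r\in[1,2]$ and use that $b$ is bounded below on $[1,4]$. This gives
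$\|g_t\|_*\le C\sqrt{\mathcal E}$ for $t\le2$. Iterating \eqref{cocycle} with a
fixed step in $[1,2]$ gives the bound for all $\ell$.
\end{proof}

If $d-k=1$, then $n(\ell)$ has exact order $\ell^{-2}$. In that case
\eqref{poincare} and Lemma \ref{lem:energy} bound the variance of $u$ given
$\xi$ only by $CT$, which is no better than \eqref{Lp}. The next lemma supplies
the gain.

\begin{lemma}\label{lem:gas}
We have $\|u-\E(u\,|\,\xi)\|_2^2\le CT^{2/3}$.
\end{lemma}

\begin{proof}
By \eqref{poincare} it is enough to bound $\int n(\ell)\|g_\ell\|_*^2\,d\ell$.
We put $K=T^{1/40}$ and $A=\{z:|x|+|v|\le K\}$. Note that
$\bE\one_A\le CK^2$.

\emph{Step 1. Particles outside $A$.} Let $s\in[1,2]$. We run the systems
$\omega$ and $\omega+z_s$ with the same arrivals, and write $F$ and $F^z$ for
the two values of the functional. Let $\Gamma$ and $\Gamma^z$ be the two values
of $1+\int_0^2|V|\,dt$. If $z$ is never hit, then $F^z=F$. Otherwise the two
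motions agree until the first hit, so that
\[
1+|x|\le C(1+|v|)\min(\Gamma,\Gamma^z).
\]
If also $z\notin A$, then $K$ satisfies the same bound. Hence, with
$\mu(z)=(1+|v|)^{120}(1+|x|)^{-60}$,
\[
|F^z-F|\,\one_{A^c}\le CK^{-60}\mu(z)
\big((\Gamma^z)^{120}|F^z|+\Gamma^{120}|F|\big).
\]
We square, integrate, and use \eqref{mecke} for the first term. The variables
$\Gamma$ and $\sum_\eta\mu^2$ have all moments, so \eqref{Lp} yields
\[
\int_1^2n(s)\,\|g_s\one_{A^c}\|_*^2\,ds
\le CK^{-120}\,\E\Big[\Gamma^{240}F^2\Big(1+\sum_\eta\mu^2\Big)\Big]
\le CT^{-2}.
\]
We may therefore fix $s\in[1,2]$ such that
\begin{equation}\label{goodstep}
\|g_s\|_*\le C,\qquad\|g_s\one_{A^c}\|_*\le C/T.
\end{equation}

\emph{Step 2. Particles inside $A$.} Let $\eta(A)$ be the number of particles
in $A$. By \eqref{mecke} and \eqref{Lp}, for every $p<\infty$,
\begin{equation}\label{localLp}
\int_0^\infty n(\ell)\,\bE\big[\one_A|g_\ell|^{2p}\big]\,d\ell
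\le C\,\E\big[|u|^{2p}(\eta(A)+K^2)\big]\le CK^2T^p.
\end{equation}

\emph{Step 3. Stopping.} Put $t_i=is$ and $m=\lfloor\ell/s\rfloor$. For a
function $f(\omega,z)$ we write $f[i]=f(\omega^z(t_i),z(t_i))$. By
\eqref{cocycle}, the sequence
\[
Y_i=\sum_{r<i}e^{-\lambda t_r}g_s[r]+e^{-\lambda t_i}g_{\ell-t_i}[i],
\qquad0\le i\le m,
\]
is a martingale given $(\omega,z)$, and $Y_0=g_\ell$. Let
$n_0=\lceil\sqrt T\,\rceil$, and let $\sigma$ be the $n_0$th index $i\ge0$ for
which $z(t_i)\in A$, with $\sigma=\infty$ if there is no such index. By
optional stopping and Jensen's inequality,
$\|g_\ell\|_*^2\le\bE Y_{\sigma\wedge m}^2$. We split $Y_{\sigma\wedge m}$ into
four pieces and use the invariance of $\bP$ in each.

The first piece is the part of the sum with $z(t_r)\in A$. It has at most $n_0$
terms. By the Cauchy--Schwarz inequality, its squared norm is at most
\[
n_0\sum_{r<m}e^{-2\lambda t_r}\|g_s\|_*^2\le Cn_0(1+\ell\wedge T).
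\]
The second piece is the rest of the sum. By \eqref{goodstep} its norm is at
most $CT^{-1}\sum_re^{-\lambda t_r}\le C$. The third piece is the last term on
the event $\sigma\ge m$. Its norm is at most $\|g_{\ell-t_m}\|_*\le C$, because
$\ell-t_m\le2$. By \eqref{bn},
\begin{equation}\label{logT}
\int_0^\infty n(\ell)(1+\ell\wedge T)\,d\ell\le C\log T.
\end{equation}
So these three pieces contribute at most $C\sqrt T\log T$ to
$\int n\|g_\ell\|_*^2\,d\ell$.

The fourth piece is the last term on the event $\sigma<m$. By H\"older's
inequality it contributes at most $I_1^{1-1/p}I_2^{1/p}$, where
\[
I_1=\int n(\ell)\,\bE\big[e^{-2\lambda t_\sigma};\sigma<m\big]\,d\ell,\qquad
I_2=\int n(\ell)\,\bE\big[e^{-2\lambda t_\sigma}
|g_{\ell-t_\sigma}[\sigma]|^{2p};\sigma<m\big]\,d\ell.
\]
If $\sigma<m$, then
$n_0e^{-2\lambda t_\sigma}\le\sum_{r<m}e^{-2\lambda t_r}\one_A[r]$. Hence
$I_1\le CK^2n_0^{-1}\log T$ by \eqref{logT}. For $I_2$ we sum over the possible
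values of $\sigma$. We use that $z(t_\sigma)\in A$ and that $n$ is decreasing.
Then \eqref{localLp} gives
\[
I_2\le\sum_{r\ge0}e^{-2\lambda t_r}
\int_0^\infty n(\ell)\,\bE\big[\one_A|g_\ell|^{2p}\big]\,d\ell\le CK^2T^{p+1}.
\]
With $p=30$ the fourth piece therefore contributes at most
\[
CK^2\,T^{\frac12+\frac3{2p}}\log T=CT^{3/5}\log T\le CT^{2/3}.\qedhere
\]
\end{proof}

It remains to control the dependence of $u$ on the state of the body. We write
$\xi=(\theta,W)$ with $W=(V,\Omega)$. Let $\pi$ be the law of $\xi$, and let
$D_K=\{\xi:|W|\le K\}$.

\begin{lemma}\label{lem:body}
Let $\phi\in L^2(\pi)$ and
$\Delta=\sup_{0\le t\le1}\|\phi(\xi(t))-\phi(\xi(0))\|_2$. Then for $K\ge7$,
\[
\iint_{D_K\times D_K}|\phi(\xi)-\phi(\xi')|^2\,d\pi\,d\pi\le e^{CK^2}\Delta^2.
\]
\end{lemma}

\begin{proof}
In this proof $\lesssim$ denotes inequality up to a factor $e^{CK^2}$. The
constant in a range such as $D_{CK}$ may be any fixed number. On $D_{CK}$ we
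may replace $\pi$ by Lebesgue measure. Let
$S_t(\theta,W)=(\theta+t\Omega,W)$ be the free motion.

Prescribe a path of the body with $|W|\le CK$. The number of particles whose
free paths meet it before time $1$ is Poisson with mean at most $CK$. In
particular, given $\xi(0)\in D_{CK}$, there is no collision before time $1$
with probability at least $e^{-CK}$. Hence
\begin{equation}\label{free}
\int_{D_{CK}}|\phi(S_t\xi)-\phi(\xi)|^2\,d\xi\lesssim\Delta^2
\qquad\text{for }|t|\le1.
\end{equation}

By \eqref{collision}, a collision at the boundary point $x$ replaces $W$ by
$W-Ja$, where $a=a(\theta,x)=(\hat n/M,\;x^\perp\!\cdot\hat n/I)$. We consider
collisions in which $|W|\le CK$, $1\le J\le CK$, and the tangential velocity of
the particle is at most $1$. Under free motion before and after such a
collision, the distance from the particle to the body has slope at least $1/2$
in absolute value at the contact. Its second derivative is $O(K^2)$ in a fixed
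neighborhood of the smooth curve $\partial B$. So there is no other contact
within a time $\tau=cK^{-2}\le1$.

Consider the event that the only collision in $[0,\tau]$ is of this kind, and
involves an initial particle with $\ell>1$. We apply the Mecke formula and
parametrize this particle by the time $s$ of the collision, the point $x$, the
impulse $J$ and the tangential velocity. The density in these variables is at
least $e^{-CK^2}$. The other particles avoid the resulting path of the body
with probability at least $e^{-CK}$. Thus
\[
\int_0^\tau\!\int_{\partial B}\int_1^{CK}\!\!\int_{D_{CK}}
\big|\phi(S_{\tau-s}(\theta,W-Ja))-\phi(S_{-s}(\theta,W))\big|^2
\,d\xi\,dJ\,dS_x\,ds\lesssim\Delta^2.
\]
By \eqref{free} we may remove $S_{\tau-s}$ and $S_{-s}$. Next, a shift by $ta$
with $|t|\le CK$ is the composition of the shifts by $-Ja$ and $(J+t)a$.
Averaging over $J\in[CK+1,CK+2]$, we obtain
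\begin{equation}\label{shift}
\int_{\partial B}\int_{-CK}^{CK}\int_{D_{CK}}
|\phi(\theta,W+ta)-\phi(\theta,W)|^2\,d\xi\,dt\,dS_x\lesssim\Delta^2.
\end{equation}

The vectors $a(\theta,x)$, $x\in\partial B$, span the space of velocities $W$.
This is clear if there is no rotation. If there is rotation and they did not
span, some nonzero rigid velocity field would be tangent to $\partial B$, and
$B$ would be a disc. By continuity, there is a set of tuples $(x_i)$ of
positive measure for which the $a(\theta,x_i)$ form a basis with determinant
bounded away from zero. We expand $W'-W$ in such a basis and apply
\eqref{shift} to each term. This gives
\[
\int\!\!\iint_{|W|,|W'|\le K}|\phi(\theta,W)-\phi(\theta,W')|^2
\,dW\,dW'\,d\theta\lesssim\Delta^2.
\]
Finally, \eqref{free} with $t=1$ and $\Omega\in[0,2\pi]$ compares any two
angles. The last two estimates together prove the lemma.
\end{proof}

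We combine the estimates of this section as follows.

\begin{theorem}\label{th:resolvent}
There is $\delta\in(0,1/2)$ such that
$\|u_\lambda\|_2\le C\lambda^{-1/2+\delta}$ for $0<\lambda\le1/2$.
\end{theorem}

\begin{proof}
We have $u-P_tu=\int_0^tP_s(V\cdot e-\lambda u)\,ds$, and the $L^2$ norm of
this function is bounded for $t\le1$. So for such $t$,
\[
\|u(\omega(t))-u(\omega(0))\|_2^2=2\,\E[u(u-P_tu)]\le C\sqrt T.
\]
Let $\phi=\E(u\,|\,\xi)$. By Lemma \ref{lem:gas}, the quantity $\Delta$ of Lemma
\ref{lem:body} satisfies $\Delta^2\le CT^{2/3}$. Since $\E\phi=0$, Lemma
\ref{lem:body} and \eqref{Lp} give
\[
\|\phi\|_2^2\le e^{CK^2}\Delta^2+C\|\phi\|_4^2\,\pi(D_K^c)^{1/2}
\le Ce^{CK^2}T^{2/3}+CTe^{-cK^2}.
\]
We take $K^2=49+\varepsilon\log T$ with a small fixed $\varepsilon>0$, and use
Lemma \ref{lem:gas} once more.
\end{proof}

\section{Proof of Theorem \ref{th:one}}\label{sec:proof1}

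We first check that the limiting variance cannot be random.

\begin{lemma}\label{lem:erg}
In System I the process $\omega(t)$ is ergodic.
\end{lemma}

\begin{proof}
Let $U$ be bounded with $P_tU=U$ for all $t$. Then
$U(\omega(t))=U(\omega(0))$ almost surely for each $t$. We repeat the first part
of the proof of Lemma \ref{lem:energy} with $F$ replaced by
$\int_0^\infty e^{-t}U(\omega(t))\,dt-U(\omega(0))$, which vanishes. This gives
$\int b\,\|D_\ell U\|_*^2\,d\ell=0$. Since $b>0$, inequality \eqref{poincare}
shows that $U$ is a function of $\xi$. By Lemma \ref{lem:body} it is constant.
\end{proof}

\begin{lemma}\label{lem:mart}
There is a square integrable martingale additive functional $\mathfrak m(t)$,
linear in $e$, such that
$\|Q(t)\cdot e-\mathfrak m(t)\|_2\le Ct^{1/2-\delta}$ for $t\ge1$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the generator of $P_t$ on $L^2(P)$. Then
$\mathcal Lu_\lambda=\lambda u_\lambda-V\cdot e$, and so
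\[
\mathfrak m_\lambda(t)=Q(t)\cdot e+u_\lambda(\omega(t))-u_\lambda(\omega(0))
-\lambda\int_0^tu_\lambda(\omega(s))\,ds
\]
is a martingale. Put $f=u_\lambda-u_{\lambda/2}$. By Theorem
\ref{th:resolvent},
\[
\|\mathfrak m_\lambda(t)-\mathfrak m_{\lambda/2}(t)\|_2^2
=-2t\,\E[f\mathcal Lf]
\le Ct\lambda\big(\|u_\lambda\|_2^2+\|u_{\lambda/2}\|_2^2\big)
\le Ct\lambda^{2\delta}.
\]
Hence $\mathfrak m_\lambda$ converges along $\lambda=2^{-i}$ to a martingale
$\mathfrak m$, and
$\|\mathfrak m(t)-\mathfrak m_\lambda(t)\|_2\le C\sqrt t\,\lambda^\delta$. Also
$\|Q(t)\cdot e-\mathfrak m_\lambda(t)\|_2\le(2+\lambda t)\|u_\lambda\|_2$. We
choose $\lambda$ comparable to $1/t$.
\end{proof}

The law of the system is invariant under rotations when $k=2$. So
$2D:=\E\,\mathfrak m(1)^2$ does not depend on $e$. Since
$\E\,\mathfrak m(t)^2=2Dt$, Lemma \ref{lem:mart} gives the estimate of
$\E|Q(t)|^2$ in the theorem.

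A square integrable martingale additive functional of a stationary ergodic
Markov process converges under diffusive scaling to a Brownian motion with the
same covariance; see \cite{KV} and \cite[Chapter 2]{KLO}. By Lemmas
\ref{lem:erg} and \ref{lem:mart}, the finite-dimensional distributions of
$\varepsilon Q(t/\varepsilon^2)$ therefore converge to the stated limit.
Tightness follows from Kolmogorov's criterion and Lemma \ref{lem:upper} with
$p=4$. The next lemma completes the proof.

\begin{lemma}
The constant $D$ is positive.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:mom} with $U=V\cdot e$, for which $\E[U\Psi]=1$. We
multiply by $\lambda e^{-\lambda t}$ and integrate over $t$. The Mecke formula
for the entries and the Markov property give
\[
1=\lambda\,\E[u\Psi]+\E[u\Psi']
+\int_0^\infty b(\ell)\,\bE\big[\chi(x)(v\cdot e)\,g_\ell\big]\,d\ell.
\]
In the last term we subtracted $u(\omega)$ from $u(\omega+z_\ell)$, which is
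allowed because $v$ has mean zero. Now $\Psi'=\sum_\eta Y$, where
$Y=(v\cdot e)\nabla\chi(x)\cdot(v-V)$. Since $\nabla\chi$ vanishes on the body,
we have $\int Y\,dz=0$ for every $\xi$. So \eqref{mecke} gives
$\E[u\Psi']=\int n(\ell)\,\bE[Yg_\ell]\,d\ell$. By \eqref{Lp}, Lemma
\ref{lem:energy} and \eqref{logT}, we conclude that
\begin{equation}\label{lower}
1\le CT^{-1/2}+C\sqrt{\mathcal E}\,\log T.
\end{equation}
Suppose that $D=0$. Then $\|Q(t)\|_2\le Ct^{1/2-\delta}$ for $t\ge1$ by Lemma
\ref{lem:mart}, and hence $\|F\|_2\le CT^{1/2-\delta}$. Lemma \ref{lem:energy}
gives $\mathcal E\le CT^{-2\delta}$. This contradicts \eqref{lower} for large
$T$.
\end{proof}

\section{Proof of Theorem \ref{th:two}}\label{sec:proof2}

Let $\mathcal C_x(t)$ be the net number of discs that cross the point $x$ from
left to right up to time $t$. Its law does not depend on $x$. In the notation
of \eqref{Jdef},
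\begin{equation}\label{average}
\mathcal J(t)=\int\varphi(x)\,\mathcal C_x(t)\,dx.
\end{equation}

\begin{lemma}\label{lem:current}
For $t\ge1$ and $p<\infty$ we have $\|\mathcal C_0(t)\|_p\le Ct^{1/4}$ and
$\|\mathcal C_0(t)\|_2\ge ct^{1/4}$.
\end{lemma}

\begin{proof}
Let $\zeta(x)=\one_{x>0}-\int_{-\infty}^x\varphi$, and put
$Z(t)=\sum_i\zeta(q_i(t))$. Then
\[
\mathcal C_0(t)=\mathcal J(t)+Z(t)-Z(0).
\]
The function $\zeta$ is bounded by $1$ and supported in $[-L,L]$. At each time
the discs form a Poisson process, so $\|Z(t)-\E Z(t)\|_p\le C\sqrt L$. By Lemma
\ref{lem:upper2},
\[
\|\mathcal C_0(t)\|_p\le C\sqrt{t/L}+C\sqrt L.
\]
The choice $L=\sqrt t$ gives the upper bound.

For the lower bound we apply Lemma \ref{lem:mom} with $\chi=\varphi$ and $U=j$.
Here
\[
\Psi'=\sum_i\varphi'(q_i)MV_i^2+\sum_\eta\varphi'(x)v^2,
\]
which has mean zero. The variance formula for Poisson sums gives
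\[
\E[j\Psi]=\alpha\int\varphi^2=\frac{c_0}L,\qquad
\|\Psi'\|_2\le CL^{-3/2},\qquad
\|\Psi(\omega(0))+\mathcal N(t)\|_2\le C\sqrt{t/L},
\]
where $c_0=\alpha\int\varphi_0^2>0$. We integrate the identity of Lemma
\ref{lem:mom} over the times in $[0,t]$. Since $\mathcal N$ is a martingale,
the result is
\[
\frac{c_0t}L=\E\big[\mathcal J(t)\big(\Psi(\omega(0))+\mathcal N(t)\big)\big]
+\int_0^t\E\big[(\mathcal J(t)-\mathcal J(s))\,\Psi'(\omega(s))\big]\,ds.
\]
By Lemma \ref{lem:upper2} the last term is at most $Ct^{3/2}L^{-2}$. We choose
$L=L_0\sqrt t$, with a constant $L_0\ge1$ so large that this term is at most
$c_0t/2L$. Then $\|\mathcal J(t)\|_2\ge c\sqrt{t/L}\ge ct^{1/4}$. Finally,
$\|\mathcal J(t)\|_2\le\|\mathcal C_0(t)\|_2$ by \eqref{average}.
\end{proof}

Let $\dots<y_{-1}<0<y_0<\dots$ be the positions of the discs at time $t$. The
discs keep their order, so $q_0(t)=y_i$ with $i=\mathcal C_0(t)$. Since the
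$y_i$ form a Poisson process, the random variable
\[
S=\sup_{i\in\mathbb Z}\,
\max\Big\{\frac{1+|y_i|}{1+|i|},\ \frac{1+|i|}{1+|y_i|}\Big\}
\]
has all moments, and its law does not depend on $t$. By its definition,
\[
S^{-1}\big(1+|\mathcal C_0(t)|\big)\le1+|q_0(t)|
\le S\big(1+|\mathcal C_0(t)|\big).
\]
The variable $q_0(0)$ also has all moments. So H\"older's inequality and Lemma
\ref{lem:current} give the upper bound of the theorem.

By the Paley--Zygmund inequality and Lemma \ref{lem:current} with $p=4$, the
event $|\mathcal C_0(t)|\ge ct^{1/4}$ has probability bounded below, uniformly
in $t\ge1$. The same holds for its intersection with the event
$\{S+|q_0(0)|\le C\}$, if $C$ is large enough. On this intersection
$|q_0(t)-q_0(0)|\ge c't^{1/4}$ for all large $t$. This proves the lower bound
for every $p\ge1$. \qed

\end{document}
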